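\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tm}{T_{\max}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{\mathcal{D}}

\title[Global solutions and blow-up in Lipschitz domains]{Global solutions and blow-up for the Keller-Segel-Navier-Stokes system in bounded Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fully parabolic Keller-Segel-Navier-Stokes system is studied in bounded Lipschitz domains for large data in critical spaces. In two dimensions, and for any bounded coupling force, solutions are shown to be global if their mass is at most an isoperimetric constant $m_\Omega$ of the domain, and to stay bounded if it is smaller. For piecewise $C^{1,\alpha}$ domains, $m_\Omega=4\theta$, where $\theta$ is the minimum of $\pi$ and the interior angles, and every larger mass is shown to admit blow-up in finite time. No symmetry is assumed. In two and three dimensions, equilibria with constant density $u_s\ge0$ and linearly stable flow are exponentially stable in the optimal range $u_s<1+\lambda_1$, where $\lambda_1$ is the first positive Neumann eigenvalue.
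\end{abstract}
\maketitle

\section{Introduction}

\noindent In the plane, the total mass of a chemotactic population decides whether diffusion can prevent its collapse. This paper examines how the threshold depends on the geometry of a nonsmooth container and on a surrounding viscous fluid.

Let $\Omega\subset\R^n$, $n\in\{2,3\}$, be a bounded Lipschitz domain. The cell density $u$, the attractant $v$, the velocity $w$ and the pressure $\Pi$ are governed by
\begin{equation}\tag{KSNS}\label{KSNS}
\left\{\begin{aligned}
\partial_tu-\Delta u+w\cdot\nabla u&=-\Div(u\nabla v),\\
\partial_tv-\Delta v+v+w\cdot\nabla v&=u,\\
\partial_tw-\Delta w+(w\cdot\nabla)w+\nabla\Pi&=uf,\qquad \Div w=0
\end{aligned}\right.
\end{equation}
in $(0,T)\times\Omega$, with $\partial_\nu u=\partial_\nu v=0$ and $w=0$ on $\partial\Omega$ and with initial value $U_0=(u_0,v_0,w_0)$. The field $f=f(x)$ is given; a constant $f$ models buoyancy. The mass $m=\int_\Omega u$ is conserved.

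Hieber, Kozono, Monniaux and Tolksdorf \cite{HKMT} proved that \eqref{KSNS} is locally well-posed in critical Besov spaces, and globally well-posed near equilibria of small density. They left open whether the known results on blow-up with buoyancy \cite{LZ}, or on its suppression by a Darcy flow \cite{HKY}, have counterparts for \eqref{KSNS}.

More is known in smooth planar domains. Without fluid, solutions are bounded if $m<4\pi$ \cite{NSY,GZ}. For $m>4\pi$, $m\notin4\pi\mathbb N$, Horstmann and Wang \cite{HW} found solutions that become unbounded in finite or infinite time. Finite-time blow-up is known for radial solutions with $m>8\pi$ \cite{HV,MW}. Fuest and Lankeit \cite{FL} deduced from this that the critical mass of a circular sector of angle $\theta\le\pi/2$ is $4\theta$, and they proved global existence for $m<4\theta$ in piecewise $C^{1,\alpha}$ domains with smallest angle $\theta$. They also record the conjecture of Nagai, Senba and Suzuki \cite{NSS} that $4\pi$ is the threshold for \emph{finite-time} blow-up in every smooth domain.

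With fluid and a potential force, Winkler \cite{W20} constructed generalized solutions for $m<2\pi$. Recently Du, Wang and Zhang \cite{DWZ} obtained bounded classical solutions for $m<4\pi$ in smooth domains. They note that the case $m=4\pi$ is open even without fluid. On $\R^2$, the critical mass has been treated by Hosono \cite{Ho} without fluid and by Wang, Wei and Zhang \cite{WWZ} with an elliptic signal equation.

Our aim is threefold. First, for $n=2$ we replace the smallness of the data in \cite{HKMT} by the condition $m\le m_\Omega$, where $m_\Omega$ is an isoperimetric constant (Theorem~\ref{thm:global}). This holds in every Lipschitz domain and includes the endpoint. Secondly, we prove finite-time blow-up for every $m>4\theta$ if the boundary has a corner of angle $\theta\le\pi$, whatever the bounded force $f$ (Theorem~\ref{thm:blow}). Together these results determine the critical mass of every piecewise $C^{1,\alpha}$ domain, and the case $f=0$, $w_0=0$ proves the conjecture above. Thirdly, for $n=2,3$ we extend the stability theorem of \cite{HKMT} to the optimal range of densities (Theorem~\ref{thm:stab}).

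The main tool is a weighted estimate of $u$ by the dissipation of the free energy, Lemma~\ref{lem:key}. For a constant weight in a smooth domain it is due to \cite{DWZ}, where, following \cite{BCC}, a sharp Gagliardo-Nirenberg inequality is combined with isoperimetry. We allow the weight to vanish, which makes the estimate usable above the critical mass. A weight vanishing on $\partial\Omega$ controls the work done by the fluid. A weight vanishing at one point, together with a Pohozaev identity, bounds the free energy from below by a small power of the dissipation. Deriving blow-up from such a bound is the method of Winkler \cite{W13} and Mizoguchi and Winkler \cite{MW} for radial solutions; see also \cite{MLL}. Our bound holds only near a prescribed measure, and we keep the solution there by a length estimate of \L ojasiewicz-Simon type \cite{Si}.

Section~\ref{sec:main} contains the setting and the results. Section~\ref{sec:local} treats local solvability and Section~\ref{sec:diss} the weighted estimate. Global existence, blow-up and stability are proved in Sections~\ref{sec:global}, \ref{sec:blow} and~\ref{sec:stab}. The constant $m_\Omega$ is computed in the appendix.

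\section{Preliminaries and Main Results}\label{sec:main}

\noindent We write $\|\cdot\|_a$ for the norm of $L^a(\Omega)$, $\Delta$ for the Neumann Laplacian, $A$ for the Stokes operator and $\IP$ for the Helmholtz projection. There is $\eps=\eps(\Omega)\in(0,\frac1{10}]$ such that, for $|\frac1q-\frac12|<\frac1{2n}+\eps$, the projection $\IP$ is bounded on $L^q$, the operators $\Delta-1$ and $-A$ generate exponentially decaying analytic semigroups on $L^q$ and $L^q_\sigma$, and
\begin{equation}\label{roots}
\dom((1-\Delta_q)^{1/2})=W^{1,q}(\Omega),\qquad \dom(A_q^{1/2})=W^{1,q}_{0,\sigma}(\Omega);
\end{equation}
see \cite{JK,GT} and the references in \cite[Sec.~2]{HKMT}. As in \cite{HKMT}, fix $p,q\in(1,\infty)$ with
\[
\tfrac n2<q<n,\qquad \tfrac nq+\tfrac2p\le3,\qquad \big|\tfrac1q-\tfrac{n+1}{2n}\big|<\tfrac\eps2,
\]
and put $\frac1{q^*}=\frac1q-\frac1n$, $\mu=\frac n{2q}+\frac1p-\frac12$ and
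\begin{gather*}
X_0=(W^{1,q'})'\times L^{q^*}\times L^q_\sigma,\qquad X_{1/2}=L^q\times W^{1,q^*}\times W^{1,q}_{0,\sigma},\\
X_1=W^{1,q}\times\dom(\Delta_{q^*})\times\dom(A_q).
\end{gather*}
A \emph{strong solution} is a solution $U=(u,v,w)$ in $\IE^T=H^{1,p}_\mu(0,T;X_0)\cap L^p_\mu(0,T;X_1)$, where the index $\mu$ stands for the time weight $t^{1-\mu}$. The trace space of $\IE^T$ is the critical space
\[
\cB=(X_0,X_{1/2})_{n/q-1,p}=B^{n/q-2}_{q,p,0}(\Omega)\times B^{n/q^*}_{q^*,p}(\Omega)\times B^{n/q-1}_{q,p,0,\sigma}(\Omega).
\]

Let $n=2$. We call $U_0$ \emph{admissible} if it belongs to $\cB$ or to $L^1\times H^1\times L^2_\sigma$, if $u_0\ge0$, and if $m=\langle u_0,1\rangle>0$. Mild solutions are defined in Section~\ref{sec:local}.

\begin{proposition}[Local existence]\label{prop:local}
Let $n=2$, $f\in L^\infty(\Omega;\R^2)$, and let $U_0$ be admissible. Then \eqref{KSNS} has a unique mild solution on a maximal interval $(0,\Tm)$. The density $u$ has mass $m$ and is continuous and strictly positive on $(0,\Tm)\times\overline\Omega$. If $U_0\in\cB$, then $U\in\IE^T$ for all $T<\Tm$.
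\end{proposition}

Let $P(E)$ be the perimeter of a measurable set $E\subset\Omega$ relative to $\Omega$, and define
\[
m_\Omega=\liminf_{|E|\to0}\frac{2P(E)^2}{|E|}.
\]
Always $0<m_\Omega\le4\pi$. If $\Omega$ is locally an epigraph with Lipschitz constant $L$, then $m_\Omega\ge4\pi-8\arctan L$; see Proposition~\ref{prop:iso}.

\begin{theorem}[Global existence and boundedness]\label{thm:global}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, $f\in L^\infty(\Omega;\R^2)$, and let $U_0$ be admissible. If $m\le m_\Omega$, then $\Tm=\infty$. If $m<m_\Omega$, then moreover
\begin{equation}\label{bounded}
\sup_{t\ge t_0}\big(\|u(t)\|_\infty+\|v(t)\|_{W^{1,4}}+\|w(t)\|_\infty\big)<\infty\qquad\text{for every }t_0>0.
\end{equation}
\end{theorem}

We say that $\Omega$ has a \emph{corner of angle} $\theta$ at $x_0$ if, near $x_0$, the boundary consists of two $C^{1,\alpha}$ arcs, $\alpha>0$, that meet at $x_0$ with interior angle $\theta$. A point near which $\partial\Omega$ is $C^{1,\alpha}$ is thus a corner of angle $\pi$.

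\begin{theorem}[Finite-time blow-up]\label{thm:blow}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with a corner of angle $\theta\in(0,\pi]$. Let $m>4\theta$, $f\in L^\infty(\Omega;\R^2)$, $w_0\in L^4_\sigma(\Omega)$ and $T>0$. Then
\[
\big\{(u_0,v_0)\in L^2(\Omega)\times W^{1,4}(\Omega):\ u_0\ge0,\ \textstyle\int_\Omega u_0=m\big\}
\]
has a relatively open subset, containing pairs of smooth positive functions, on which
\[
\Tm<T\qquad\text{and}\qquad\limsup_{t\to\Tm}\|u(t)\|_2=\infty .
\]
\end{theorem}

Combining the two theorems with Proposition~\ref{prop:iso} gives the following.

\begin{corollary}[Critical mass]\label{cor}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with piecewise $C^{1,\alpha}$ boundary, let $\theta_\Omega$ be the minimum of $\pi$ and its interior angles, and let $f\in L^\infty(\Omega;\R^2)$. All solutions with admissible data of mass $m$ are global if and only if $m\le4\theta_\Omega$.
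\end{corollary}

We do not claim that $m_\Omega$ is optimal in every Lipschitz domain. Also, the preceding results require $f\in L^\infty$, whereas \cite{HKMT} and the next theorem allow $f\in L^n$.

Let now $n\in\{2,3\}$. For a constant $u_s\ge0$ let $w_s\in W^{1,n}_{0,\sigma}\cap L^\infty$ solve the stationary Navier-Stokes system with force $u_sf$; see \cite[Lem.~4.1]{HKMT}. Then $U_s=(u_s,u_s,w_s)$ is an equilibrium. We call $w_s$ \emph{linearly stable} if all eigenvalues of $w\mapsto Aw+\IP[(w_s\cdot\nabla)w+(w\cdot\nabla)w_s]$, understood weakly on $H^1_{0,\sigma}$, have positive real part. By the energy estimate this holds if $u_s\|f\|_{W^{-1,2}}$ is small. It also holds if $f$ is a gradient of any size, since then $w_s=0$. Let $\lambda_1$ be the first positive eigenvalue of $-\Delta$.

\begin{theorem}[Stability]\label{thm:stab}
Let $n\in\{2,3\}$, $f\in L^n(\Omega;\R^n)$, $0\le u_s<1+\lambda_1$, and let $w_s$ be linearly stable. Then there are $\omega,\kappa,C>0$ such that every $U_0\in\cB$ with $\langle u_0,1\rangle=u_s|\Omega|$ and $\|U_0-U_s\|_{\cB}\le\kappa$ gives rise to a unique global strong solution, and
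\begin{equation}\label{decay}
\|t\mapsto e^{\omega t}(U(t)-U_s)\|_{\IE^\infty}\le C\|U_0-U_s\|_{\cB}.
\end{equation}
If $f$ is a gradient and $u_s\ge1+\lambda_1$, this conclusion is false.
\end{theorem}

For smooth domains without fluid, stability in this range is due to Jiang \cite{Ji}. The statement of \cite[Thm.~2.3]{HKMT} restricts only the product $u_sf$, but its proof also uses that $u_s$ is small \cite[Lem.~4.2]{HKMT}. Theorem~\ref{thm:stab} shows that a restriction on $u_s$ is necessary.

We close the section with two tools for $n=2$. Define $r\in(4,5]$ by $\frac1r=\frac14-\frac\eps2$, so that $q^*<r$. Let $S(t)$ be $e^{t(\Delta-1)}$ or $e^{-tA}\IP$, and read $\Div$ as the adjoint of $-\nabla$. By \eqref{roots}, the Gagliardo-Nirenberg inequality and duality, we have for $1\le a\le b\le\infty$ with $a\le r$ and $b\ge2$
\begin{equation}\label{semi}
\begin{aligned}
\|S(t)\phi\|_b&\le Ct^{\frac1b-\frac1a}\|\phi\|_a,\\
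\|S(t)\phi\|_{W^{1,b}}&\le Ct^{\frac1b-\frac1a-\frac12}\|\phi\|_a&&\text{if }b\le r,\\
\|S(t)\Div\phi\|_b&\le Ct^{\frac1b-\frac1a-\frac12}\|\phi\|_a&&\text{if }a\ge r'.
\end{aligned}
\end{equation}

Next, let $0\le\phi\in H^1(\Omega)$ and $\fm>0$, and suppose that $2P(E)^2\ge\fm|E|$ for all $E\subset\{\phi>0\}$. By the P\'olya-Szeg\H{o} argument, see \cite{Ci}, the radially decreasing rearrangement $\phi^*$ on $\R^2$ satisfies $\int|\nabla\phi^*|^2\le\frac{8\pi}{\fm}\|\nabla\phi\|_2^2$. We apply to $\phi^*$ the inequality $\pi\int\psi^6\le\int|\nabla\psi|^2\int\psi^4$ on $\R^2$ of Del Pino and Dolbeault \cite{DD}, and Moser's inequality \cite{Mo} in the form $\int_Be^\psi\le C|B|\exp(\frac1{16\pi}\int|\nabla\psi|^2)$ for $\psi\in H^1_0(B)$. This gives
\begin{equation}\label{sharp}
\|\phi\|_6^6\le\frac8{\fm}\|\nabla\phi\|_2^2\|\phi\|_4^4,\qquad \int_\Omega e^\phi\le C\exp\Big(\frac{\|\nabla\phi\|_2^2}{2\fm}\Big).
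\end{equation}

\section{Local solvability and bounds for the velocity}\label{sec:local}

\noindent In Sections~\ref{sec:local}--\ref{sec:blow} we assume $n=2$ and $f\in L^\infty$. We use Kato's method \cite{Ka}. Put $Z=L^2\times W^{1,4}\times L^4_\sigma$ and
\[
[U]_T=\sup_{0<t<T}\Big(t^{\frac12}\|u(t)\|_2+t^{\frac12-\frac1r}\big(\|v(t)\|_{W^{1,r}}+\|w(t)\|_r\big)\Big).
\]
A \emph{mild solution} is a function $U\in C((0,T);L^2\times W^{1,r}\times L^r_\sigma)$ that satisfies Duhamel's formula and $[U]_t\to0$ as $t\to0$. The nonlinearity is denoted by
\[
\Phi(U,U)=-\big(\Div(u(w+\nabla v)),\ w\cdot\nabla v,\ \IP\Div(w\otimes w)\big).
\]

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Write Duhamel's formula as $U=U^0+\mathcal LU+\mathcal Q(U,U)$. Here $U^0$ is the uncoupled linear evolution, $\mathcal L$ comes from the sources $u$ and $uf$, and $\mathcal Q$ from $\Phi$. For $T\le1$, H\"older's inequality and \eqref{semi} lead to integrals $\int_0^t(t-s)^{-\alpha}s^{-\beta}ds=Ct^{1-\alpha-\beta}$ with
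\[
(\alpha,\beta)=(\tfrac12+\tfrac1r,1-\tfrac1r),\qquad(\tfrac12+\tfrac1r,1-\tfrac2r),\qquad(1-\tfrac1r,\tfrac12).
\]
These belong to the first component of $\mathcal Q$, to its other two components, and to $\mathcal L$. Hence $\mathcal L$ and $\mathcal Q$ are bounded for $[\,\cdot\,]_T$, uniformly in $T\le1$. By \eqref{roots} and \eqref{semi}, $[U^0]_1$ is bounded by the norm of $U_0$ in either data space; for $\cB$, interpolate between $X_0$ and $X_{1/2}$. By density, $[U^0]_T\to0$ as $T\to0$. Since $\mathcal L^2=0$, the equation reads $U=(1+\mathcal L)(U^0+\mathcal Q(U,U))$, and the contraction principle gives existence and uniqueness. If $U_0\in Z$, the iteration also converges in $C([0,T];Z)$, where all kernels are $O((t-s)^{-3/4})$, and $T$ depends only on $\|U_0\|_Z$.

Locally in $(0,\Tm)$ the drift $b=w+\nabla v$ is bounded in $L^4$, and $u$, $w\cdot\nabla v$, $w\otimes w$ are bounded in $L^2$. The linear Hilbert space theory therefore gives, locally in time,
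\begin{equation}\label{reg}
\begin{gathered}
u\in L^2(H^1)\cap H^1((H^1)'),\qquad v\in L^2(\dom(\Delta_2))\cap H^1(L^2),\\
w\in L^a(H^1_{0,\sigma})\cap W^{1,a}((H^1_{0,\sigma})')\quad(1<a<\infty).
\end{gathered}
\end{equation}
Mass is conserved. If $b$ is replaced by $1_{\{t>\tau\}}b$ in the linear equation for $u$, the solution is nonnegative, as one sees by testing with its negative part. It converges to $u$ as $\tau\to0$, because $[U]_\tau\to0$. Thus $u\ge0$. After flattening the boundary and reflecting evenly, the H\"older estimate and Harnack inequality of \cite{AS} show that $u$ is continuous and strictly positive up to $\partial\Omega$.

Using \eqref{semi} in Duhamel's formula, one passes from $u\in L^2$ to $L^3$, $L^6$, $L^\infty$, and from $w\in L^4$ to $L^8$, $L^\infty$. Hence, for $0<\tau<t$,
\begin{equation}\label{smooth}
\|u(t)\|_\infty+\|w(t)\|_\infty\le C\Big(\tau,\ \sup_{[t-\tau,t]}\|U\|_Z\Big).
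\end{equation}
It follows that $\Phi(U,U)\in L^p_{\rm loc}((0,\Tm);X_0)$, so $U$ is strong for $t>0$ by maximal regularity \cite[Prop.~2.6]{HKMT}. If $U_0\in\cB$, then near $t=0$ it coincides with the solution of \cite[Thm.~2.1]{HKMT}, which is the limit of the same Picard iterates.
\end{proof}

The regularity \eqref{reg} and the positivity of $u$ justify the chain rules below. After a shift in time we may assume $U_0\in Z$.

The next lemma bounds the velocity in terms of the mass alone. Related estimates in smooth domains are in \cite{FW}.

\begin{lemma}\label{lem:fluid}
If $U_0\in Z$, then $\|v(t)\|_1\le\max\{m,\|v_0\|_1\}$ and $\|w(t)\|_4\le C$ for all $t<\Tm$, where $C$ depends only on $\Omega$, $m\|f\|_\infty$ and $\|w_0\|_4$.
\end{lemma}

\begin{proof}
The first bound follows by testing with approximations of $\operatorname{sign}v$. For $\kappa\ge1$ let
\[
w_1(t)=\int_0^te^{-(t-s)(A+\kappa)}\IP(uf)\,ds,\qquad w_2=w-w_1.
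\]
By \eqref{semi} with $a=1$ and $b=4$, we have $\|w_1\|_4\le C\kappa^{-1/4}$. Moreover,
\begin{align*}
\tfrac12\tfrac d{dt}\|w_2\|_2^2+\|\nabla w_2\|_2^2&=\int_\Omega\big(\kappa w_2+(w\cdot\nabla)w_2\big)\cdot w_1\\
&\le C\|w_1\|_4\big(\kappa+\|w_1\|_4+\|\nabla w_2\|_2\big)\|\nabla w_2\|_2 .
\end{align*}
For a fixed large $\kappa$ we obtain $\frac d{dt}\|w_2\|_2^2+\|\nabla w_2\|_2^2\le C$. By the inequalities of Poincar\'e and Ladyzhenskaya, $y=\|w\|_4$ satisfies $\int_Iy^4\le C$ on every interval $I\subset[0,\Tm)$ of length at most $2$.

Let $J\subset I$ be a compact interval with left end point $s$. Duhamel's formula gives
\[
y(t)\le C(1+y(s))+C\int_s^t(t-\tau)^{-3/4}y(\tau)^2\,d\tau\qquad(t\in J).
\]
By the Hardy-Littlewood-Sobolev inequality, the $L^{12}(J)$-norm of the integral is at most $C\|y\|_{L^4(J)}\|y\|_{L^{12}(J)}$. If $\|y\|_{L^4(J)}$ is small, it follows that $\|y\|_{L^{12}(J)}\le C(1+y(s))$, and then $\sup_Jy\le C(1+y(s))^2$ by H\"older's inequality. Every $I$ splits into a bounded number of such intervals $J$. Since every interval of length $1$ contains a time at which $y\le C$, the claim follows.
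\end{proof}

\begin{lemma}\label{lem:cont}
If $U_0\in Z$ and $\sup_{t<\Tm}\|u(t)\|_2<\infty$, then $\Tm=\infty$ and \eqref{bounded} holds.
\end{lemma}

\begin{proof}
Testing the second equation with $v$ bounds $\|v\|_2$. By \eqref{semi} and Lemma~\ref{lem:fluid},
\[
\|v(t)\|_{W^{1,4}}\le C(t-s)^{-3/4}+C\int_s^t(t-\tau)^{-3/4}\big(1+\|v(\tau)\|_{W^{1,4}}\big)\,d\tau .
\]
The singular Gronwall lemma, applied on intervals of length at most $1$, shows that $U$ is bounded in $Z$. Hence $\Tm=\infty$, and \eqref{smooth} applies.
\end{proof}

\section{Estimates by the dissipation}\label{sec:diss}

\noindent A \emph{state} is a pair $(u,v)$ with $u\in H^1(\Omega)\cap C(\overline\Omega)$, $\min u>0$, $\int_\Omega u=m$ and $v\in\dom(\Delta_2)$. A solution defines a state at almost every time. We set
\begin{gather*}
F=\int_\Omega(u\log u-uv)+\tfrac12\|v\|_{H^1}^2,\qquad g=\Delta v-v+u,\qquad h=\sqrt u\,\nabla(\log u-v),\\
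\Lambda=3+\|g\|_2^2+\|h\|_2^2 .
\end{gather*}
Thus $F$ is the free energy and $\Lambda-3$ its dissipation. We split $v=V+z$, where $V=(1-\Delta)^{-1}u\ge0$ and $z=-(1-\Delta)^{-1}g$. Constants may depend on $\Omega$ and $m$.

By \eqref{roots}, $(1-\Delta)^{-1}\Div$ maps $L^a$ to $W^{1,a}$ for $a=\frac43$ and $a=4$. By real interpolation it maps the Lorentz space $L^{2,1}$ to functions with gradient in $L^{2,1}$, and these are bounded. Duality, $\int_\Omega V=m$ and Sobolev's inequality give
\begin{equation}\label{V}
\|\nabla V\|_{L^{2,\infty}}\le C,\qquad\|V\|_a\le C_a\quad(a<\infty).
\end{equation}
From \eqref{roots} and Ladyzhenskaya's inequality for $(1-\Delta)^{1/2}z$ we get
\begin{equation}\label{z}
\|\nabla z\|_4^2\le C\|z\|_{H^1}\|g\|_2\le C\Lambda .
\end{equation}

Discs $B=B(y,R)$ are closed. We write $u(B)=\int_{B\cap\Omega}u$ and
\[
\fm(B)=\inf\big\{2P(E)^2/|E|:\ E\subset B\cap\Omega,\ |E|>0\big\}.
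\]
If $B\subset\Omega$, then $\fm(B)=8\pi$.

\begin{lemma}\label{lem:key}
Let $(u,v)$ be a state, $0<\delta<1$, and let $\rho:\R^2\to[0,\Lambda^{-1/2}]$ be $1$-Lipschitz and positive in $\Omega$. Assume that
\begin{equation}\label{sub}
u(B)\le(1-\delta)\fm(B)\qquad\text{for all }B=B(y,\delta\rho(y)),\ y\in\Omega .
\end{equation}
Then $\|\rho u\|_2\le C$, where $C$ depends only on $\Omega$, $m$ and $\delta$.
\end{lemma}

\begin{proof}
Put $\psi=(\rho^2u)^{1/4}$, $\sigma=(\psi-1)_+$ and
\[
J=\int_\Omega|\nabla\sigma|^2,\qquad I=\int_\Omega\sigma^6\rho^{-2}.
\]
Both are finite, since $\sigma=0$ where $\rho^2\le1/\|u\|_\infty$. Note that
\begin{equation}\label{low}
\sigma^k\rho^{-2}\le\psi^k\rho^{-2}\le u\qquad\text{on }\{\psi>1\}\text{ for }0\le k\le4 .
\end{equation}

\emph{Step 1.} Multiply $\nabla\log u=\nabla v+h/\sqrt u$ by $\nabla\phi$, where $\phi=(\psi^2-1)_+$, and integrate. On $\{\psi>1\}$ we have $\nabla\log u=4\nabla\sigma/\psi-2\nabla\rho/\rho$ and $\nabla\phi=2\psi\nabla\sigma$. Therefore
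\[
8J=\int_\Omega(u-g-v)\phi+\int_{\{\psi>1\}}2\psi\nabla\sigma\cdot\Big(\frac{2\nabla\rho}\rho+\frac h{\sqrt u}\Big).
\]
On that set, $\psi/\rho\le\sqrt u$ and $\psi/\sqrt u\le\rho\le\Lambda^{-1/2}$. So the last integral is at most $C\sqrt J$. Since $\phi\le\rho\sqrt u$ and $\|g+v\|_2\le C\Lambda^{1/2}$, we have $\int|g+v|\phi\le C$. Finally, $u\phi\le(1+\sigma)^6\rho^{-2}$ on $\{\psi>1\}$. With \eqref{low} we conclude that
\begin{equation}\label{step1}
8J\le(1+\tfrac\delta2)I+C+C\sqrt J .
\end{equation}

\emph{Step 2.} Let $0<\eta\le\delta/4$. For $y\in\R^2$ with $\rho(y)>0$ put $B_y=B(y,\eta\rho(y))$ and $B_y'=B(y,(1-\eta)\eta\rho(y))$. On $B_y$ we have $|\rho-\rho(y)|\le\eta\rho(y)$. If $B_y$ contains a point $x\in\Omega$, then $B_y\subset B(x,\delta\rho(x))$. Take a cutoff $0\le\chi\le1$ supported in $B_y$, with $\chi=1$ on $B_y'$ and $|\nabla\chi|\le C_\eta/\rho(y)$. We apply \eqref{sharp} to $\chi\sigma$ and use $\sigma^4\le\rho^2u$ and \eqref{sub}:
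\[
\int_{B_y'\cap\Omega}\sigma^6\le8(1-\delta)(1+\eta)^3\rho(y)^2\int_{B_y\cap\Omega}\big(|\nabla\sigma|^2+C_\eta\sigma^2\rho^{-2}\big).
\]
Divide by $\pi\eta^2\rho(y)^4$ and integrate in $y$. For fixed $x\in\Omega$, each of the sets $\{y:x\in B_y\}$ and $\{y:x\in B_y'\}$ lies between the discs about $x$ of radii $(1\pm2\eta)\eta\rho(x)$. Fubini's theorem and \eqref{low} give $I\le8(1-\delta)(1+C\eta)J+C_\eta$. For small $\eta$ this means $I\le8(1-\frac\delta2)J+C$. Together with \eqref{step1} it yields $I+J\le C$.

\emph{Step 3.} We have $\rho u=\psi^4/\rho\le C\sigma^4/\rho+C\sqrt u$. By the embedding $W^{1,1}(\Omega)\subset L^2(\Omega)$,
\[
\|\sigma^4/\rho\|_2\le C\int_\Omega\big(\sigma^3|\nabla\sigma|\rho^{-1}+\sigma^4\rho^{-2}\big)\le C\big(\sqrt{IJ}+m\big).\qedhere
\]
\end{proof}

Our first application controls the fluid. It allows arbitrary concentration at the boundary, as long as the concentrating mass stays away from $8\pi$. Put
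\[
N=\int_\Omega(u+|\nabla v|^2)|w|^2 .
\]

\begin{proposition}\label{prop:energy}
Let $U_0\in Z$ and $0<\delta\le\frac14$. There are $C_0,C_1>0$, depending only on $\Omega$, $m$, $\delta$ and on upper bounds for $\|f\|_\infty$, $\|v_0\|_1$, $\|w_0\|_4$, such that $\cE=F+C_0\|w\|_2^2$ satisfies
\begin{equation}\label{energy}
\cE'+\tfrac14(\Lambda+N)\le C_1
\end{equation}
at almost every time at which $u(B)\le6\pi$ for all discs $B$ of radius $\delta$.
\end{proposition}

\begin{proof}
Let $d=\dist(\cdot,\R^2\setminus\Omega)$ and $\rho=\min\{d,\Lambda^{-1/2}\}$. Lemma~\ref{lem:key} gives $\|\rho u\|_2\le C$, and hence $\|\rho^{1/2}u\|_{4/3}\le C$.

Fix $x\in\Omega$. On $B=B(x,d(x)/2)$, the function $V$ is the sum of the logarithmic potential of $(u-V)1_B$ and a harmonic function. By \eqref{V}, the gradient of the latter is bounded in $L^{2,\infty}(B)$, so it is at most $C/d(x)$ at $x$. Since $\rho\ge\rho(x)/2$ on $B$ and $\|V\|_3\le C$, we find
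\[
|\nabla V|\le\frac Cd+\frac{C\mathcal R}{\rho^{1/2}},\qquad\mathcal R(x)=\int_\Omega\frac{\rho(y)^{1/2}u(y)}{|x-y|}\,dy .
\]
The Hardy-Littlewood-Sobolev inequality gives $\|\mathcal R\|_4\le C$. Hardy's inequality gives $\|w/d\|_2\le C\|\nabla w\|_2$, and therefore also $\||w|^2/d\|_2\le C\|\nabla(|w|^2/d)\|_1\le C\|\nabla w\|_2^2$. Consequently,
\[
\int_\Omega(u+|\nabla V|^2)|w|^2\le C\|w/d\|_2^2+C\big\||w|^2/\rho\big\|_2\le C\|\nabla w\|_2^2+C\Lambda^{1/2}\|w\|_4^2 .
\]
By Lemma~\ref{lem:fluid}, $\|w\|_4+\|z\|_1\le C$. From $\|z\|_{H^1}^2\le\|z\|_2\|g\|_2$ and Nash's inequality $\|z\|_2^2\le C\|z\|_1\|z\|_{H^1}$ we get $\|z\|_{H^1}\le C\Lambda^{1/3}$. So $\|\nabla z\|_4^2\le C\Lambda^{5/6}$ by \eqref{z}. Altogether there is $C_0$ with
\begin{equation}\label{N}
N\le C_0\|\nabla w\|_2^2+C\Lambda^{5/6}.
\end{equation}

Testing the three equations with $\log u-v$, $-g$ and $w$ gives
\begin{gather*}
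F'=-\|g\|_2^2-\|h\|_2^2+\int_\Omega\big(\sqrt u\,w\cdot h+g\,w\cdot\nabla v\big)\le\tfrac12(3-\Lambda+N),\\
\tfrac d{dt}\|w\|_2^2+2\|\nabla w\|_2^2\le2\|f\|_\infty\sqrt{mN}.
\end{gather*}
With \eqref{N} we obtain $\cE'\le-\frac12\Lambda-\frac32N+C\Lambda^{5/6}+C\sqrt N$, which implies \eqref{energy}.
\end{proof}

\section{Global existence up to the critical mass}\label{sec:global}

\noindent At the critical mass we use that a part of the population stays spread out during any finite time. Functionals of the product form used below are familiar from the theory of generalized solutions; see \cite{LW}.

\begin{lemma}\label{lem:spread}
Let $U_0\in Z$ and $\inf u_0>0$. There is $C>0$, depending on the data, such that
\[
\int_\Omega\min\{u(t),1\}\ge|\Omega|\exp(-Ce^t)\qquad(0<t<\Tm).
\]
\end{lemma}

\begin{proof}
Let $\kappa=e^t$ and $\Theta=u^{-1}e^{-\kappa v}$. In the derivative of $\int\Theta$, the transport terms add up to $-\int w\cdot\nabla\Theta=0$. The terms of order zero add up to $-\int(\kappa'v+\kappa(u-v))\Theta=-\kappa\int u\Theta\le0$. Thus
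\[
\frac d{dt}\int_\Omega\Theta\le-\int_\Omega\Theta\Big(2|\nabla\log u|^2+2(\kappa-1)\nabla\log u\cdot\nabla v+\kappa(\kappa-1)|\nabla v|^2\Big).
\]
The quadratic form is nonnegative because $(\kappa-1)^2\le2\kappa(\kappa-1)$. Hence $\int\Theta\le C$. Jensen's inequality and $\|v\|_1\le C$ give $\int\log u\ge-Ce^t$. Since $\int\log_+u\le m$, also $\int\log\min\{u,1\}\ge-Ce^t$. A second use of Jensen's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
After a shift in time, $U_0\in Z$, and $u$ is continuous and positive on $[0,\Tm)\times\overline\Omega$. Assume either that $m<m_\Omega$, or that $m=m_\Omega$ and $\Tm<\infty$. By Lemma~\ref{lem:cont}, it suffices to bound $\|u\|_2$ in both cases. Using Lemma~\ref{lem:spread} in the second case, we find $0<m_1<m_2<m_\Omega$ such that $u_1=(u-1)_+$ satisfies
\[
\int_\Omega u_1(t)\le m_1\qquad(0<t<\Tm).
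\]

We first bound $F$ from below, as in \cite{NSY,GZ}. Let $\beta=(m_2/m_1)^{1/2}>1$ and $\ell=\log(|\Omega|^{-1}\int e^{\beta|v|})\ge0$. Since $\|v\|_1\le C$, the set $\{\beta|v|>k\}$ has small measure for a large constant $k$. So \eqref{sharp} applies to $(\beta|v|-k)_+$ with $\fm=m_2$, and gives $m_1\ell\le\frac12\|\nabla v\|_2^2+C$. The inequality $ab\le a\log a+e^b$ with $a=u_1$ and $b=\beta|v|-\ell$ yields
\[
\beta\int_\Omega uv\le\beta\int_\Omega u_1|v|+C\le\int_\Omega u\log u+\tfrac12\|\nabla v\|_2^2+C .
\]
Hence $\cE\ge F\ge-C$.

For small $\delta$, every disc of radius at most $\delta$ satisfies $u(B)\le m_1+\pi\delta^2\le(1-\delta)\fm(B)$. Lemma~\ref{lem:key} with $\rho\equiv\Lambda^{-1/2}$ gives $\|u\|_2^2\le C\Lambda$. As $(1-\Delta)v=u-g$, it follows that
\begin{equation}\label{byLambda}
\|u\|_2^2+\|v\|_{H^1}^2+\|\Delta v\|_2^2\le C\Lambda,\qquad\cE\le C\Lambda .
\end{equation}
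Since $m\le4\pi$, the inequality \eqref{energy} holds at almost every time. With \eqref{byLambda} it gives $\cE'+c\,\cE\le C$ for some $c>0$, so $\cE$ is also bounded above. Integrating \eqref{energy}, we find $\int_I\Lambda\le C$ on all intervals $I$ of length at most $1$.

Finally, testing the first equation with $u$ gives
\[
\tfrac12\tfrac d{dt}\|u\|_2^2+\|\nabla u\|_2^2=-\tfrac12\int_\Omega u^2\Delta v\le C\|u\|_2\|u\|_{H^1}\|\Delta v\|_2 .
\]
Thus $\frac d{dt}\|u\|_2^2\le C\Lambda\|u\|_2^2$. Because $\int_I(\Lambda+\|u\|_2^2)\le C$, the uniform Gronwall lemma bounds $\|u\|_2$ on $(0,\Tm)$.
\end{proof}

\section{Blow-up above the critical mass}\label{sec:blow}

\noindent Let $x_0$ be a corner of angle $\theta\le\pi$, and let $m>4\theta$. Fix $m_1<m$ and $m_2$ with $4\theta<m_1<m_2$, where $m_2<4\pi$ if $\theta<\pi$, and $m_2=5\pi$ if $\theta=\pi$. We work near the measure
\[
u_*=m_1\delta_{x_0}+\frac{m-m_1}{|\Omega|}\,dx
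\]
in the distance $\mathsf d(u,\tilde u)=\sup\{\int\phi\,d(u-\tilde u):\operatorname{Lip}\phi\le1\}$ between measures of mass $m$ on $\overline\Omega$. Fix a small $R>0$. Testing with cutoff functions, we find $\eta>0$ such that $\mathsf d(u,u_*)\le2\eta$ implies
\begin{equation}\label{loc}
u(B(x_0,3R))\le m_2,\qquad u(B(y,R/4))\le m_\Omega/4\quad\text{if }|y-x_0|\ge R .
\end{equation}
Let $\Gamma=\{x_0\}$ if $\theta<\pi$, and $\Gamma=\partial\Omega\cap B(x_0,2R)$ if $\theta=\pi$. We first show that $u$ can concentrate below the scale $\Lambda^{-1/2}$ at only one point.

\begin{lemma}\label{lem:centre}
For every state satisfying \eqref{loc} there is $a\in\Gamma$ such that $\|\rho u\|_2\le C$ for $\rho(x)=\min\{|x-a|,\Lambda^{-1/2}\}$. The constant does not depend on the state.
\end{lemma}

\begin{proof}
If $\theta<\pi$, let $a=x_0$. If $\theta=\pi$, consider the discs with centre in $\Gamma$, radius at most $R$ and mass at least $3\pi$. Let $B(a,\ell)$ be one of least radius, and put $a=x_0$ if there is none.

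We verify \eqref{sub} for $B=B(y,\delta\rho(y))$ and small $\delta$. If $|y-x_0|\ge R$, it follows from \eqref{loc} and $\fm(B)\ge m_\Omega/2$. If $|y-x_0|<R$ and $B\subset\Omega$, it follows from $u(B)\le5\pi$. In the remaining case, $B$ contains a boundary point $b$ close to $x_0$. The doubled disc then meets $\partial\Omega$ in a single $C^1$ arc; for $\theta<\pi$ this uses $\rho(y)\le|y-x_0|$. Flattening this arc shows that $\fm(B)\ge4\pi-o(1)$ as $\delta\to0$, uniformly in $y$. If $\theta<\pi$ we are done, because $u(B)\le m_2<4\pi$.

If $\theta=\pi$, we claim that $u(B)<3\pi$. Otherwise $B(b,2\delta\rho(y))$ competes in the choice of $a$, so $\ell\le2\delta\rho(y)$. The discs $B$ and $B(a,\ell)$ intersect, since both lie in $B(x_0,3R)$, whose mass is at most $5\pi$. Hence $0<|y-a|\le3\delta\rho(y)\le3\delta|y-a|$, a contradiction. Now Lemma~\ref{lem:key} applies.
\end{proof}

We use logarithmic coordinates about $a$. Let $S_\tau=\{(s,\vartheta):s>\tau,\ 0<\vartheta<\theta\}$. If $R$ is small, there is for each $a\in\Gamma$ an injective conformal map $\Psi:S_0\to\Omega$ that takes the two long sides into $\partial\Omega$ and satisfies
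\begin{equation}\label{conf}
\begin{gathered}
|\Psi-a|\simeq|\Psi'|\simeq e^{-s},\qquad|\Psi'|^2=c_ae^{-2s}\big(1+O(e^{-\gamma s})\big),\\
\Psi(S_0)\supset\Omega\cap B(a,c).
\end{gathered}
\end{equation}
Here $0<\gamma<1$, $c_a\simeq1$, and all constants are uniform in $a$. Indeed, the map $x\mapsto(x-x_0)^{\pi/\theta}$ turns the two arcs into one $C^{1,\gamma}$ arc. Choose a $C^{1,\gamma}$ Jordan domain that agrees near $0$ with the image of the corner, and a Riemann map $\Xi$ from the upper half-plane onto it with $\Xi(0)=0$. By the Kellogg-Warschawski theorem \cite[Thms.~3.5, 3.6]{Po}, $\Xi'$ is H\"older continuous and nonzero up to the boundary near $0$. With a small $c'>0$ and the real number $\xi_a$ corresponding to $a$, take
\[
\Psi(s,\vartheta)=x_0+\Xi\big(\xi_a-c'e^{-\pi(s+i\vartheta)/\theta}\big)^{\theta/\pi}.
\]

\begin{proposition}\label{prop:loj}
There is $C_2>0$ such that $F\ge-C_2\Lambda^{1/4}$ for every state satisfying \eqref{loc}.
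\end{proposition}

\begin{proof}
We have
\[
F=\int_\Omega u\big(\log u-\tfrac12V\big)+\tfrac12\|z\|_{H^1}^2,
\]
so it suffices to bound the integral from below. Take $a$ and $\rho$ from Lemma~\ref{lem:centre}, and let $\tau=\log\Lambda>1$.

\emph{Step 1: The outer region.} On $\Omega'=\Omega\setminus\Psi(S_\tau)$ we have $\rho\ge c/\Lambda$. So $\|u\|_{L^2(\Omega')}\le C\Lambda$, and $\|u\|_{L^{8/7}(\Omega')}\le C\Lambda^{1/4}$ by interpolation with the mass. Since $\|V\|_8\le C$ and $u\log u\ge-1$, the integral over $\Omega'$ is at least $-C\Lambda^{1/4}$.

\emph{Step 2: The equations on the strip.} Put $\hat u=c_ae^{-2s}\,u\circ\Psi$ and $W=V\circ\Psi$. Then $\nabla W\in L^2(S_0)$, and $W$ satisfies the Neumann condition on the long sides. Define $k$ and $j$ by
\begin{equation}\label{strip}
-\Delta W=\hat u+k,\qquad\partial_s\hat u=\hat u(\partial_sW-2)+j .
\end{equation}
By \eqref{conf} and the identity $\nabla u-u\nabla V=\sqrt u\,h+u\nabla z$,
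\[
|k|\le Ce^{-\gamma s}\hat u+Ce^{-2s}W,\qquad|j|\le Ce^{-3s}\big(\sqrt u\,|h|+u|\nabla z|\big)\circ\Psi .
\]
On $\Psi(S_{\tau-1})$ we have $|x-a|\le C\rho$. We change variables and use Lemma~\ref{lem:centre}, \eqref{V} and \eqref{z}. For $s\ge\tau-1$ this gives
\begin{equation}\label{errors}
\begin{gathered}
\|\hat u\|_{L^1\cap L^2(S_s)}\le C,\qquad\|k\|_{L^1\cap L^2(S_s)}\le Ce^{-\gamma s},\\
\|j\|_{L^1(S_s)}\le Ce^{-s}\|h\|_2+C\|\rho u\|_2\,e^{-s/2}\|\nabla z\|_4\le C\Lambda^{1/2}e^{-s/2}.
\end{gathered}
\end{equation}
Moreover, $\|W\|_{L^2(S_{\tau-1}\setminus S_\tau)}\le Ce^{\tau/8}\|V\|_{16}\le C\Lambda^{1/8}$.

Write $W=\overline W(s)+W^\perp$, where $\overline W$ is the mean in $\vartheta$, and put
\[
M(s)=\int_{S_s}\hat u,\qquad K(s)=\int_{S_s}k .
\]
Averaging the first equation in \eqref{strip} and using $\overline W{}'\in L^2$, we find
\begin{equation}\label{mean}
\theta\overline W{}'=M+K,\qquad\text{and hence}\qquad|\overline W(s)|\le C\Lambda^{1/8}+C(s-\tau)\quad(s\ge\tau).
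\end{equation}
Let $\chi(s)$ be a cutoff with $\chi=0$ for $s\le\tau-1$ and $\chi=1$ for $s\ge\tau$. Testing the same equation with $\chi^2W^\perp$ gives
\[
\int|\nabla(\chi W^\perp)|^2=\int|\chi'W^\perp|^2+\int(\hat u+k)\chi^2W^\perp .
\]
By Poincar\'e's inequality in $\vartheta$ it follows that
\begin{equation}\label{perp}
\|W^\perp\|_{H^1(S_\tau)}\le C\Lambda^{1/8}.
\end{equation}

\emph{Step 3: The Pohozaev identity.} Let
\[
G=\frac{M(4\theta-M)}{2\theta},\qquad Q(s)=\frac12\int_0^\theta\big(|\partial_sW^\perp|^2-|\partial_\vartheta W^\perp|^2\big)\,d\vartheta .
\]
By reflection, $W$ is locally $H^2$ up to the long sides. Thus \eqref{strip} and \eqref{mean} give
\begin{align*}
Q'&=-\int_0^\theta(\hat u+k)\,\partial_sW^\perp\,d\vartheta,\\
-M''&=-M'\Big(\frac{M+K}\theta-2\Big)+\int_0^\theta\big(\hat u\,\partial_sW^\perp+j\big)\,d\vartheta .
\end{align*}
Since $G'=-M'(M/\theta-2)$, the function $H=-M'+Q-G$ satisfies
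\[
H'=-\frac{M'K}\theta+\int_0^\theta\big(j-k\,\partial_sW^\perp\big)\,d\vartheta .
\]
As $M'$ and $Q$ are integrable and $G\to0$, the function $H$ tends to $0$ along a sequence $s\to\infty$. By \eqref{errors} and \eqref{perp}, $|H(s)|\le C\Lambda^{1/8}e^{-\gamma s}+C\Lambda^{1/2}e^{-s/2}$ for $s\ge\tau$. Therefore
\begin{equation}\label{quant}
\int_\tau^\infty|G|\le\int_\tau^\infty\big(|M'|+|Q|+|H|\big)\le C\Lambda^{1/4}.
\end{equation}
In other words, the mass $M$ is close to $0$ or to $4\theta$ on most scales.

\emph{Step 4: The inner region.} By \eqref{conf},
\[
\int_{\Psi(S_\tau)}u\big(\log u-\tfrac12V\big)=\int_{S_\tau}\big(1+O(e^{-\gamma s})\big)\,\hat u\,\big(\log\hat u+2s-\log c_a-\tfrac12W\big).
\]
We use $\hat u|\log\hat u|\le1+\hat u^2$ and \eqref{errors}--\eqref{perp}. They show that the terms containing $O(e^{-\gamma s})$, $\log c_a$ or $W^\perp$ contribute $O(\Lambda^{1/8})$. Since $u$ is bounded, $M$ decays exponentially. So we may integrate by parts, and \eqref{mean} and \eqref{quant} give
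\[
\int_{S_\tau}\hat u\big(2s-\tfrac12\overline W\big)=M(\tau)\big(2\tau-\tfrac12\overline W(\tau)\big)+\int_\tau^\infty\Big(G-\frac{MK}{2\theta}\Big)\ge-C\Lambda^{1/4}.
\]
It remains to bound $\int\hat u\log\hat u$. Let $s_0=\inf\{s\ge\tau:M(s)\le2\theta\}$ and $\zeta(s)=\min\{s-\tau,|s-s_0|\}$. Then $|\zeta'|\le1$ and $\zeta(\tau)=\zeta(s_0)=0$. Also $|M-4\theta|\le|G|$ on $(\tau,s_0)$ and $M\le|G|$ on $(s_0,\infty)$. Hence
\[
\int_{S_\tau}\hat u\,\zeta=\int_\tau^{s_0}\zeta'(M-4\theta)+\int_{s_0}^\infty\zeta'M\le\int_\tau^\infty|G|\le C\Lambda^{1/4}.
\]
Since $\hat u\log\hat u\ge-\hat u\zeta-e^{-\zeta}$ and $\int_{S_\tau}e^{-\zeta}\le3\theta$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blow}]
We first construct the data. For large $L$ let $E_L=\Omega\cap B(x_0,e^{-L})$ and
\[
u_L=m_1\frac{1_{E_L}}{|E_L|}+\frac{m-m_1}{|\Omega|},\qquad v_L=\frac{m_1}\theta\min\Big\{L,\log_+\frac1{|x-x_0|}\Big\}.
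\]
Then $\mathsf d(u_L,u_*)\to0$ as $L\to\infty$, and $\|v_L\|_1<C_3$ for some constant $C_3$. Furthermore,
\[
\int_\Omega u_L\log u_L=2m_1L+O(1),\quad\int_\Omega u_Lv_L\ge\frac{m_1^2}\theta L,\quad\|v_L\|_{H^1}^2=\frac{m_1^2}\theta L+o(L).
\]
Since $m_1>4\theta$, we get $F(u_L,v_L)\to-\infty$. So for every $Y$ the conditions
\begin{equation}\label{data}
\mathsf d(u_0,u_*)<\eta,\qquad\|v_0\|_1<C_3,\qquad F(u_0,v_0)+C_0\|w_0\|_2^2<-Y
\end{equation}
define a nonempty relatively open set, which contains smooth positive pairs by density. Here $C_0$, and $C_1$ below, come from Proposition~\ref{prop:energy} with $\delta=R/4$. They do not depend on $Y$.

Take data satisfying \eqref{data}, and let $[0,T_1)\subset[0,\Tm)$ be the largest interval on which $\mathsf d(u(t),u_*)<2\eta$. There \eqref{loc} holds, so all discs of radius $R/4$ have mass at most $5\pi$. The function $y=-\cE$ is continuous at $t=0$. By Propositions~\ref{prop:energy} and~\ref{prop:loj}, it satisfies almost everywhere on $(0,T_1)$
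\[
y'\ge\tfrac14(\Lambda+N)-C_1,\qquad y\le C_2\Lambda^{1/4}.
\]
Let $Y\ge C_2(8C_1)^{1/4}$. Whenever $y>Y$ we then have $\Lambda\ge8C_1$. Hence $y$ is increasing and
\begin{equation}\label{ode}
y'\ge\tfrac18(\Lambda+N)\ge c\,y^4\quad\text{on }(0,T_1),\qquad c=\tfrac18C_2^{-4}.
\end{equation}
If $\operatorname{Lip}\phi\le1$, the first equation of \eqref{KSNS} and \eqref{ode} give
\[
\Big|\frac d{dt}\int_\Omega u\phi\Big|=\Big|\int_\Omega(uw-\sqrt u\,h)\cdot\nabla\phi\Big|\le\sqrt{2m(\Lambda+N)}\le C\sqrt{y'}\le C\,\frac{y'}{y^2}.
\]
Thus $\mathsf d(u(t),u_0)\le C/Y$ on $(0,T_1)$. For large $Y$ this is less than $\eta/2$, which forces $T_1=\Tm$. Now \eqref{ode} yields $\Tm\le(3cY^3)^{-1}$, and this is less than $T$ for large $Y$. By Lemma~\ref{lem:cont}, $\|u\|_2$ is unbounded.
\end{proof}

\section{Stability of equilibria}\label{sec:stab}

\noindent Let $n\in\{2,3\}$, and let $\mathcal X_j\subset X_j$ be the subspace on which the first component has mean zero. Writing $U$ now for the deviation from $U_s$, the system becomes $U'+(\cA+\cA_s)U=\Phi(U,U)$, where
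\begin{align*}
\cA U&=\big(-\Delta u,\ (1-\Delta)v-u,\ Aw-\IP(uf)\big),\\
\cA_sU&=\big(\Div(uw_s+u_s\nabla v),\ w_s\cdot\nabla v,\ \IP[(w_s\cdot\nabla)w+(w\cdot\nabla)w_s]\big).
\end{align*}
We use the following facts from \cite[Lem.~2.5, Prop.~2.6, Lem.~3.4, Sec.~4]{HKMT}. The operator $\cA$ with domain $\mathcal X_1$ has maximal $L^p_\mu$-regularity on $\mathcal X_0$. The map $\Phi:\IE^\infty\times\IE^\infty\to L^p_\mu(0,\infty;\mathcal X_0)$ is bounded. Finally, $\dom(A_q)\subset W^{1,q^*}_{0,\sigma}$.

The new ingredient is a quadratic form that does not see the drift $w_s$.

\begin{lemma}\label{lem:spec}
If $0\le u_s<1+\lambda_1$ and $w_s$ is linearly stable, then every eigenvalue $\zeta$ of $\cA+\cA_s$ on $\mathcal X_0$ has positive real part.
\end{lemma}

\begin{proof}
Let $(u,v,w)\in\mathcal X_1$ be an eigenvector. Then $v,w\in H^1$ and $u\in L^2$. The first equation gives $\Delta u\in(H^1)'$, and so $u\in H^1$, because $\Delta$ is injective on the mean-free functions in $W^{1,q}$. If $u=v=0$, the claim follows from the linear stability of $w_s$. Integrating the second equation shows that $\zeta=1$ or $\int v=0$. So we may assume that $\xi=(u,v)^\top$ is nonzero and has mean zero. It solves $\mathsf M(-\Delta)\xi+w_s\cdot\nabla\xi=\zeta\xi$, where
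\[
\mathsf M(\lambda)=\begin{pmatrix}\lambda&-u_s\lambda\\-1&\lambda+1\end{pmatrix}.\qquad\text{Put}\qquad\mathsf S=\begin{pmatrix}2&-1\\-1&1+2u_s\lambda_1\end{pmatrix}.
\]
The matrix $\mathsf S$ is positive definite. So is $\mathsf S\mathsf M(\lambda_1)$: it is symmetric, its first entry is $2\lambda_1+1$, and its determinant is $(1+4u_s\lambda_1)\lambda_1(1+\lambda_1-u_s)$. The derivative $\mathsf M'$ is constant, and the symmetric part of $\mathsf S\mathsf M'$ is
\[
\begin{pmatrix}2&-1-u_s\\-1-u_s&1+u_s+2u_s\lambda_1\end{pmatrix}.
\]
Its determinant $1-u_s^2+4u_s\lambda_1$ is positive. This is clear for $u_s\le1$, and for $u_s>1$ it follows from $u_s^2-1<2u_s\lambda_1$. Hence $\mathsf S\mathsf M(\lambda)$ has positive definite symmetric part for all $\lambda\ge\lambda_1$.

We test the equation with $\mathsf S\xi$ and take real parts. The drift term vanishes, since $w_s$ is solenoidal and $\mathsf S$ is constant and symmetric. Expanding $\xi$ in Neumann eigenfunctions, with coefficients $\xi_k\in\mathbb C^2$, gives
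\[
\operatorname{Re}\zeta\int_\Omega\langle\mathsf S\xi,\xi\rangle=\sum_{k\ge1}\operatorname{Re}\langle\mathsf S\mathsf M(\lambda_k)\xi_k,\xi_k\rangle>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Since $w_s\in L^\infty\cap W^{1,n}$, the operator $\cA_s$ is bounded from $\mathcal X_{1/2}$ to $\mathcal X_0$. It is thus a perturbation of lower order, and $\cA+\cA_s$ has compact resolvent and maximal regularity on bounded intervals. By Lemma~\ref{lem:spec}, its spectrum lies in $\{\operatorname{Re}\zeta>2\omega\}$ for some $\omega>0$. Therefore $\cA+\cA_s-\omega$ has maximal $L^p_\mu$-regularity on $(0,\infty)$; see \cite[Sec.~3.5]{PS}. The function $\tilde U=e^{\omega t}U$ has to solve
\[
\tilde U'+(\cA+\cA_s-\omega)\tilde U=e^{-\omega t}\Phi(\tilde U,\tilde U).
\]
For small data, the contraction principle in $\IE^\infty$ gives a solution and \eqref{decay}. Uniqueness follows from \cite[Thm.~2.1]{HKMT}.

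Now let $f$ be a gradient, so that $w_s=0$, and let $u_s\ge1+\lambda_1$. Then $\det\mathsf M(\lambda_1)\le0$, so $\mathsf M(\lambda_1)$ has a real eigenvector $\xi$ with eigenvalue $\zeta\le0$. Let $\phi_1$ be a Neumann eigenfunction for $\lambda_1$, and let $U_\delta$ be the deviation with initial value $\delta(\xi\phi_1,0)$. If \eqref{decay} were true, then $\Phi(U_\delta,U_\delta)=O(\delta^2)$. So $U_\delta/\delta$ would converge in every $\IE^T$, $T<\infty$, to the solution of the linear problem, and this solution would inherit the exponentially weighted bound. That is impossible, because its first two components are $e^{-\zeta t}\xi\phi_1$.
\end{proof}

\section{Appendix: The isoperimetric constant}

\begin{proposition}\label{prop:iso}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Then $0<m_\Omega\le4\pi$. If $\Omega$ is locally an epigraph with Lipschitz constant $L$, then $m_\Omega\ge4\pi-8\arctan L$. If $\partial\Omega$ is piecewise $C^1$, then $m_\Omega=4\theta_\Omega$.
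\end{proposition}

\begin{proof}
At a boundary point with a tangent cone of angle $\theta$, the sets $E=\Omega\cap B(x,R)$ satisfy $2P(E)^2/|E|\to4\theta$ as $R\to0$. Since $\partial\Omega$ has a tangent almost everywhere, the upper bounds follow.

The lower bounds are local. Suppose that finitely many open sets cover $\overline\Omega$ and that $P(E)^2\ge2\theta|E|$ whenever $E$ lies in one of them. By the coarea formula, $\sqrt{2\theta}\|\phi\|_2\le|D\phi|(\Omega)$ for $BV$ functions supported in one of these sets. A partition of unity gives $\sqrt{2\theta|E|}\le P(E)+C|E|$ for all $E$, and hence $m_\Omega\ge4\theta$.

An epigraph with Lipschitz constant $L$ is stable under addition of a sector $\Sigma$ of radius $1$ and angle $\theta=\pi-2\arctan L$. By the Brunn-Minkowski inequality, the relative $\delta$-neighbourhood of a compact subset $E$ has measure at least $|E+\delta\Sigma|\ge|E|+\delta\sqrt{2\theta|E|}$. Applied to level sets of Lipschitz functions, this gives $\sqrt{2\theta}\|\phi\|_2\le\|\nabla\phi\|_1$, and by approximation $P(E)^2\ge2\theta|E|$.

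Finally, in an infinite sector of angle $\theta\in(0,2\pi)$ one has $P(E)^2\ge2\min\{\theta,\pi\}|E|$ for bounded sets $E$; see \cite{LP} for $\theta\le\pi$ and \cite{CGR} for $\theta>\pi$. A piecewise $C^1$ domain is locally the image of such sectors under bi-Lipschitz maps with constants arbitrarily close to $1$. Hence $m_\Omega\ge4\theta_\Omega$.
\end{proof}

\end{document}
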